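\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\clA}{\mathcal{A}}
\newcommand{\clB}{\mathcal{B}}
\newcommand{\clD}{\mathcal{D}}
\newcommand{\clL}{\mathcal{L}}
\newcommand{\clO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ee}{\mathrm{e}}

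\begin{document}

\title[Non-vanishing of Gopakumar--Vafa invariants]{Non-vanishing of Gopakumar--Vafa invariants and existence of pseudo-holomorphic curves in Calabi--Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth projective Calabi--Yau $3$-fold $X$ with $H^1(X,\clO_X)=0$ has infinitely many non-zero Gopakumar--Vafa invariants. Their classes span $H_2(X,\bQ)$, and their maximal genus grows exactly quadratically with the degree. It follows that, for every tame almost complex structure, the classes of pseudo-holomorphic curves span $H_2(X,\bQ)$. This is a counterpart in dimension $6$ of Taubes' existence theorem. The proof combines wall-crossing with an asymptotic form of the Bayer--Macr\`i--Toda inequality, which we establish for all such $X$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a projective Calabi--Yau $3$-fold, by which we mean a smooth connected complex projective variety of dimension $3$ with $K_X\simeq\clO_X$ and $H^1(X,\clO_X)=0$. The Gromov--Witten invariants of $X$ are encoded by the Gopakumar--Vafa invariants, or BPS numbers, $n_{A,h}$ through the identity
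\begin{align}\label{eqn:GV}
\sum_{\substack{A\ne0\\ g\ge0}}\GW_{A,g}\,t^{2g-2}q^A=\sum_{\substack{A\ne0\\ h\ge0}}n_{A,h}\sum_{k\ge1}\frac1k\left(2\sin\frac{kt}2\right)^{2h-2}q^{kA}.
\end{align}
The $n_{A,h}$ are integers \cite{IP} and vanish for $h\gg0$ when $A$ is fixed \cite{DIW}. They are closely tied to counts of embedded curves. If $A$ is primitive, $n_{A,h}$ is the signed number of embedded $J$-holomorphic curves of class $A$ and genus $h$ for a generic $J$ \cite{Zin,DW}. For twice a primitive class, Bai--Swaminathan \cite{BS} have constructed an integer count of embedded curves modeled on Taubes' Gromov invariant \cite{Tau-Gr}.

In dimension $4$, the strength of the Gromov invariant comes from a \emph{non-vanishing} theorem. When $b^+>1$, a non-zero canonical class has invariant $\pm1$, and it is therefore represented by a pseudo-holomorphic curve for every compatible almost complex structure \cite{Tau-SW}. To our knowledge, it was not known whether every projective Calabi--Yau $3$-fold has even one non-zero BPS number. Algebraic curves in $X$ are plentiful, but their moduli spaces have expected dimension $0$, and all of them could disappear when the almost complex structure is deformed. This is what happens for abelian $3$-folds. In this paper we show that it never happens when $H^1(X,\clO_X)=0$.

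\subsection{Statement of the main Theorems}
No assumption is made on the Picard rank or the fundamental group of $X$.

\begin{Theorem}[Non-vanishing]\label{thm:main}
Let $H$ be a very ample divisor class on $X$. There exist a non-zero effective divisor class $D$, a class $A_0\in\overline H_2(X,\bZ)$, a rational number $\Omega\ne0$ and quadratic polynomials $h(l)$ and $\chi(l)$, both with leading term $\frac s2l^2$ where $s=H^2\cdot D$, such that the following hold.
\begin{enumerate}[\normalfont(i)]
\item Put $A_l=A_0+l\,H\cdot D$. For every sufficiently large integer $l$,
\begin{align}\label{eqn:main}
n_{A_l,h(l)}=(-1)^{\chi(l)-1}\chi(l)\,\Omega\ne0,\qquad n_{A_l,h}=0\quad\text{for }h>h(l).
\end{align}
\item There is a constant $C$ such that $n_{A,h}\ne0$ implies
\begin{align}
h\le\frac{(H\cdot A)^2}{2s}+C\,H\cdot A.
\end{align}
\end{enumerate}
In particular, infinitely many BPS numbers are non-zero, and the coefficient $\frac1{2s}$ in {\normalfont(ii)} is optimal.
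\end{Theorem}

The integer $s$ is the least degree of a $2$-dimensional sheaf class on $X$ whose generalized Donaldson--Thomas invariant is non-zero, and $\Omega$ is one of these invariants. That such a class exists is part of what we prove.

\begin{Theorem}[Spanning]\label{thm:span}
The classes $A$ for which some $n_{A,h}$ is non-zero span $H_2(X,\bQ)$.
\end{Theorem}

These theorems have the following symplectic consequence. A \emph{$J$-curve} is a simple $J$-holomorphic map from a closed connected Riemann surface. We write $e_{A,g}$ for Ionel--Parker's virtual count of embedded clusters, recalled in Section \ref{sec:application}. It is the invariant with which the Gromov invariant of \cite{BS} is compared in that paper.

\begin{Corollary}[Existence of curves]\label{cor:curves}
Let $\omega$ be a symplectic form on $X$ which is deformation equivalent to a K\"ahler form.
\begin{enumerate}[\normalfont(i)]
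\item For every $\omega$-tame almost complex structure $J$, the classes of $J$-curves span $H_2(X,\bQ)$.
\item We have $e_{A,g}\ne0$ for infinitely many pairs $(A,g)$, and the classes $A$ which occur span $H_2(X,\bQ)$.
\end{enumerate}
\end{Corollary}

\begin{remark}[Scope]
The non-zero invariants in \eqref{eqn:main} have large genus, and we prove nothing about rational curves. A single curve can carry infinitely many non-zero BPS numbers, so we do not claim that every $J$ has infinitely many curves. Our argument does not apply to symplectic Calabi--Yau $3$-folds which are not deformation equivalent to projective ones.
\end{remark}

\subsection{Ingredients of the proof}
By Pardon's theorem \cite{Par}, the BPS numbers can be computed from stable pairs. After dualizing, stable pairs become the objects of rank $-1$ in $D^b(X)$ which are semistable for the tilt slope $\nu_{a,b}$ when $a$ is large. We decrease $a$ until no semistable object is left, and add up the contributions of the walls that we cross.

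The first ingredient is a \emph{necessary} condition for semistable objects to exist. Bayer--Macr\`i--Toda \cite{BMT} conjectured the inequality below with right side $0$. That conjecture fails on some Calabi--Yau $3$-folds \cite{MaS}. We show that it always holds up to an error controlled by the discriminant $\Delta$.

\begin{Theorem}[special case of Theorem \ref{thm:BG}]\label{thm:intro-BG}
There is a constant $C=C(X,H)$ with the following property. If $E$ is $\nu_{a,b}$-semistable of rank $0$ or $\pm1$, with $\nu_{a,b}(E)=0$ and $a\ge(1+\Delta(E))^{1/6}$, then
\begin{align}
\ch_3^b(E)-\frac{a^2}6H^2\cdot\ch_1^b(E)\le C\,(1+\Delta(E))^{7/6}.
\end{align}
\end{Theorem}

What matters is that the exponent is smaller than the scale-invariant value $3/2$. This is enough to determine every wall for the structure sheaf of a hypersurface of large degree, which gives the second ingredient.

\begin{Theorem}[see Theorem \ref{thm:divisor}]\label{thm:intro-divisor}
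For $k\gg0$, the generalized Donaldson--Thomas invariant of the class $\ch\clO(k)-\ch\clO(-k)$ is non-zero.
\end{Theorem}

The third ingredient transfers this non-vanishing from surfaces to curves. One cannot simply count curves on the hypersurfaces of Theorem \ref{thm:intro-divisor}, since curves on surfaces of smaller degree might cancel them. Instead, among all $2$-dimensional classes with non-zero invariant, we choose a class $w$ of least degree and, subject to this, of largest normalized $\ch_3$. We need to know nothing about the geometry of the sheaves in this class. Extremality alone implies that the wall-crossing formula for $w-\ch\clO(-l)$ has a single non-zero term when $l\gg0$. Theorem \ref{thm:span} follows from a version of this argument relative to a hyperplane in $H_2(X,\bQ)$.

\subsection{Relations with other work}

\subsubsection{Castelnuovo bounds}
The BPS numbers of maximal genus were predicted in many examples by Katz--Klemm--Vafa \cite{KKV}. Results of the type of Theorem \ref{thm:main} were proved for the quintic by Liu--Ruan \cite{LR}. For Picard rank one they were obtained by Alexandrov--Feyzbakhsh--Klemm--Pioline--Schimannek \cite{AFKPS}, assuming the Bayer--Macr\`i--Toda inequality. Z.~Liu \cite{Liu} proved upper bounds on the genus in Picard rank one without that assumption. The use of tilt stability for such questions goes back to Macr\`i--Schmidt \cite{MS}. The main new point here is the lower bound, valid for every $X$.

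As an illustration, for the quintic one has $D=H$, $\Omega=5$, $h(l)=1+\frac52l(l+1)$ and $\chi(l)=5+\frac52l(l-1)$. Already for $l=2$, formula \eqref{eqn:main} gives the known value $-50$ in degree $10$ and genus $16$.

\subsubsection{Counting $2$-dimensional sheaves}
The relation between counts of curves and counts of $2$-dimensional sheaves was proposed by Denef--Moore \cite{DM} and developed by Toda \cite{Tod-BG} and Feyzbakhsh--Thomas \cite{FT-S,FT}, under forms of the Bayer--Macr\`i--Toda conjecture. The two walls which we cross are taken from these works, and Theorem \ref{thm:intro-divisor} was known under their hypotheses. The descent in \S\ref{subsec:descent} follows Bayer--Macr\`i--Stellari \cite{BMS}, and the estimates in \S\ref{subsec:prep} follow the method of Le Potier and Simpson \cite[Section 3.3]{HL}. Our bookkeeping by rays is that of Bousseau \cite{Bou}.

\subsection{Technical remarks concerning wall-crossing}\label{subsec:technical}
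We use the Joyce--Song formula \cite{JS} for tilt stability, as set up in \cite[Section 4]{FT}. The main theorems of \cite{FT} assume a form of the Bayer--Macr\`i--Toda conjecture, but the wall-crossing formula does not depend on it. Besides Joyce's Hall algebra formalism, it needs two facts. First, tilt-semistable objects of a fixed class and finite slope form an open substack of finite type in the stack of complexes; see \cite[Section 4]{PiT} and \cite[Section 25]{BLMNPS}. This concerns only the first tilt of $\Coh(X)$ and rests on the classical Bogomolov inequality. Second, the Behrend function identities hold for complexes \cite{Tod-Hall}. The form of the formula that we use is stated as Theorem \ref{thm:wc}.

\subsection{Structure of the paper}
Section \ref{sec:review} collects the results that we quote. Section \ref{sec:BG} proves the necessary condition for semistability. In Section \ref{sec:walls} we analyze walls in ranks $0$ and $-1$. Theorems \ref{thm:main} and \ref{thm:span} are proved in Section \ref{sec:proofs}, and Corollary \ref{cor:curves} in Section \ref{sec:application}.

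\subsection*{Conventions.}
We write $\overline H_2(X,\bZ)$ for integral homology modulo torsion. Invariants of a class in this group are summed over its lifts. We identify $H_2(X,\bQ)$ with $H^4(X,\bQ)$. The very ample class $H$ is fixed, $\clO(j)=\clO_X(jH)$ and $\delta=H^3$. The letter $C$ denotes a positive constant which depends only on $(X,H)$ and may change from line to line.

\section{Review of tilt stability and wall-crossing}\label{sec:review}

\subsection{Tilt stability}
By Serre duality $H^2(X,\clO_X)=0$, so every class in $H^2(X,\bZ)$ comes from a line bundle. For $L\in H^2(X,\bR)$, write $L=\ell H+L_\perp$ with $H^2\cdot L_\perp=0$. By the Hodge index theorem, $\langle N,N'\rangle=-H\cdot N\cdot N'/\delta$ is a positive definite inner product on the classes orthogonal to $H^2$.

\begin{Definition}[Numerical invariants]
A \emph{class} is an element $v$ of $\ch(K(X))\subset H^{2*}(X,\bQ)$. For $b\in\bR$, put $\ch^b(v)=\ee^{-bH}v$ and
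\begin{align}
r=\ch_0,\qquad c^b=\frac{H^2\cdot\ch^b_1}{\delta},\qquad e^b=\frac{H\cdot\ch^b_2}{\delta},\qquad f^b=\frac{\ch^b_3}{\delta}.
\end{align}
We omit the superscript when $b=0$, and write $\mu=c/r$. The \emph{discriminant} $\Delta=(c^b)^2-2re^b$ is independent of $b$.
\end{Definition}

We will often use the discreteness of $c\in\delta^{-1}\bZ$ and $\Delta\in\delta^{-2}\bZ$.

\begin{Definition}[Tilt stability]
Let $\Coh^b\subset D^b(X)$ be the abelian category of complexes $E$ with cohomology in degrees $-1$ and $0$ such that $\mathcal H^{-1}(E)$ is torsion-free with Harder--Narasimhan slopes $\mu\le b$, while $\mathcal H^0(E)$ modulo torsion has Harder--Narasimhan slopes $\mu>b$. For $a>0$, put
\begin{align}
\nu_{a,b}=\frac{e^b-a^2r/2}{c^b},
\end{align}
with $\nu_{a,b}=+\infty$ if $c^b=0$. An object $E\in\Coh^b$ is \emph{$\nu_{a,b}$-semistable} if $\nu_{a,b}(E')\le\nu_{a,b}(E/E')$ for every non-zero proper subobject $E'$.
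\end{Definition}

We follow each class along the curve on which its slope vanishes.

\begin{Definition}[Rays and splittings]\label{def:ray}
A class $v$ is \emph{admissible} if $\Delta(v)\ge0$ and either $r(v)\ne0$ or $c(v)>0$. Its \emph{mass} and \emph{excess} at height $a\ge0$ are
\begin{align}
m_a(v)=\sqrt{\Delta(v)+a^2r(v)^2},\qquad x_a(v)=m_a(v)-a|r(v)|.
\end{align}
For $a>0$ there is a unique $b=b_a(v)$ with $c^b(v)=m_a(v)$ and $e^b(v)=a^2r(v)/2$. The points $(a,b_a(v))$ form the \emph{ray} of $v$. We say that $v$ is \emph{realized at height $a$} if it is the class of a $\nu_{a,b}$-semistable object for $b=b_a(v)$.

A \emph{splitting} of $v$ at height $a$ is an unordered decomposition $v=v_1+\cdots+v_p$ into admissible classes realized at height $a$, such that $b_a(v_i)=b_a(v)$ for all $i$ and the vectors $(r(v_i),m_a(v_i))$ are not all proportional. A height at which $v$ has a splitting is a \emph{wall} for $v$.
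\end{Definition}

The excess is non-increasing in $a$. It equals $c(v)$ if $r(v)=0$, and
\begin{align}\label{eqn:excess}
x_a(v)\le\min\left\{\sqrt{\Delta(v)},\ \frac{\Delta(v)}{2a}\right\}\qquad\text{if }r(v)=\pm1.
\end{align}
The following facts are standard; see \cite[Theorem 3.5, Corollary 3.11 and Appendix B]{BMS}.

\begin{Theorem}\label{thm:standard}
\begin{enumerate}[\normalfont(i)]
\item A $\nu_{a,b}$-semistable object satisfies $\Delta\ge0$ and
\begin{align}\label{eqn:strong-Bog}
H\cdot\left((\ch^b_1)^2-2\ch_0\ch^b_2\right)\ge-C\,(c^b)^2.
\end{align}
\item The objects $\clO(j)$ for $j>b$ and $\clO(j)[1]$ for $j\le b$ are $\nu_{a,b}$-semistable.
\item The walls for an admissible class $v$ form a locally finite subset of $(0,\infty)$. On each interval of the complement, the set of semistable objects of class $v$ is constant along the ray. These objects remain semistable at the endpoints of the interval which lie in $(0,\infty)$.
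\end{enumerate}
\end{Theorem}

In particular, if $0<\theta\le a$, if $v$ is realized at height $a$ and if $v$ has no wall in $(\theta,a]$, then $v$ is realized at height $\theta$.

\begin{Lemma}[Splittings]\label{lem:split}
Let $v=v_1+\cdots+v_p$ be a splitting at height $a$.
\begin{enumerate}[\normalfont(i)]
\item Every non-empty partial sum of the $v_i$ is admissible, is realized at height $a$ and has the same value of $b_a$. The mass $m_a$ is additive on these sums.
\item For $0\le\theta<a$, we have $\sum_im_\theta(v_i)<m_\theta(v)$. In particular, $\Delta(v_i)<\Delta(v)$.
\item If $r(v)=0$, then $c(v)\ge2a$.
\item If $r(v)=\pm1$ and $x_a(v)<2a$, then the splitting has the form $v=u+\sum_iw_i$ with $r(u)=r(v)$ and $r(w_i)=0$, and
\begin{align}\label{eqn:excess-add}
x_a(v)=x_a(u)+\textstyle\sum_ic(w_i).
\end{align}
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (i) holds because a direct sum of semistable objects of slope $0$ is semistable, and $m_a=c^b$. For (ii), note that $m_\theta^2=m_a^2-(a^2-\theta^2)r^2$ is a Lorentzian form in $(r,m_a)$. The vectors $(r(v_i),m_a(v_i))$ lie in its closed forward cone and are not all proportional, so the reverse triangle inequality is strict. Parts (iii) and (iv) follow from $a\sum_i|r(v_i)|\le m_a(v)$, since the ranks $r(v_i)$ are not all zero.
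\end{proof}

Thus a class with $\Delta=0$ has no walls, and a class $w$ of rank $0$ has no walls above $c(w)/2$. A class $v$ of rank $\pm1$ has no walls in $[a,\infty)$ as soon as
\begin{align}\label{eqn:no-wall}
x_a(v)<\min\{2a,\ \delta^{-1}\}.
\end{align}
The semistable objects above the last wall are known; see \cite[Lemma 2.7]{BMS} and, for rank $-1$, \cite[Section 3]{Tod-BG}. Recall from \cite{PT} that a stable pair is a complex $I^\bullet=[\clO_X\to F]$ with $F$ pure of dimension $1$ and with $0$-dimensional cokernel. We allow $F=0$.

\begin{Theorem}[Large heights]\label{thm:large}
Let $v$ be admissible and let $a$ lie above all walls for $v$. Consider the semistable objects of class $v$ at height $a$.
\begin{enumerate}[\normalfont(i)]
\item If $r(v)=0$, they are $2$-dimensional sheaves.
\item If $r(v)=1$, they are torsion-free sheaves.
\item If $r(v)=-1$, they are exactly the objects $\clL\otimes(I^\bullet)^\vee[1]$ of class $v$, where $\clL$ is a line bundle and $I^\bullet$ is a stable pair.
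\end{enumerate}
\end{Theorem}

A class $v$ of rank $-1$ can be written uniquely as
\begin{align}\label{eqn:rank-1}
v=-\ee^{L}(1,0,-A,n),\qquad L(v)=-\ch_1(v),\quad A(v)=\ch_2(v)+\tfrac12\ch_1(v)^2.
\end{align}
In Theorem \ref{thm:large}(iii), we have $L=c_1(\clL)$, $A=[F]$ and $n=\chi(F)$.

\begin{Definition}[Normalized third Chern character]
For an admissible class $v$, put $\kappa(v)=f^{c/r}(v)$ if $r\ne0$ and $\kappa(v)=f^{e/c}(v)$ if $r=0$. With $b=b_a(v)$, also put
\begin{align}
F_a(v)=f^b(v)-\frac{a^2}6c^b(v).
\end{align}
\end{Definition}

Both $\Delta$ and $\kappa$ are unchanged by multiplication by $\ee^{H}$. The quantity $F_a$ is additive in a splitting at height $a$. Expanding the definitions gives
\begin{align}\label{eqn:F}
F_a=\kappa-\frac{a^2c}6\quad\text{if }r=0,\qquad\qquad F_a=\kappa-\frac{m_a\Delta}{3r^2}\quad\text{if }r\ne0.
\end{align}
Hence $F_a(v)$ is non-increasing in $a$. For the class \eqref{eqn:rank-1}, we have
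\begin{align}\label{eqn:Delta-kappa}
\Delta(v)=|L_\perp|^2+\frac{2H\cdot A}\delta,\qquad \delta\,\kappa(v)=-n+L_\perp\cdot A-\frac{L_\perp^3}6.
\end{align}
The same formula for $\Delta$ holds for the rank $1$ class $\ee^L(1,0,-A,-n)$.

\begin{remark}\label{rem:Delta0}
A class with $\Delta=0$ which is realized at some height is realized at all heights. By Theorem \ref{thm:large} and \eqref{eqn:Delta-kappa}, such a class equals $-\ee^{\ell H}$ if its rank is $-1$, and $\ee^{\ell H}-n[\mathrm{pt}]$ if its rank is $1$. Here $\ell\in\bQ$.
\end{remark}

\subsection{Counting invariants}
Let $\chi(v,v')=\int_Xv^\vee v'\operatorname{td}(X)$ be the Euler form, which is skew-symmetric. Let $\tau\ge1$ be the number of numerically trivial line bundles on $X$. Let $P_{n,A}$ be the stable pair invariants of \cite{PT}. Thus $P_{0,0}=1$, and $P_{n,0}=0$ for $n\ne0$.

For an admissible class $v$, denote by $\DT^+_a(v)$ and $\DT^-_a(v)$ the generalized Donaldson--Thomas invariants counting the semistable objects of class $v$ at points of its ray just above and just below height $a$. They are rational numbers.

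\begin{Theorem}[Wall-crossing; \cite{JS}, {\cite[Section 4]{FT}}]\label{thm:wc}
The numbers $\DT^\pm_a(v)$ vanish unless $v$ is realized at height $a$. Away from the walls, they agree and are locally constant in $a$. At a wall, we have a finite sum
\begin{align}\label{eqn:wc}
\DT^+_a(v)-\DT^-_a(v)=\sum_{v=v_1+\cdots+v_p}C(v_1,\ldots,v_p)\prod_{i=1}^p\DT^-_a(v_i)
\end{align}
over the splittings at height $a$, with rational coefficients. If $p=2$ and the pieces are ordered so that $r(v_1)/m_a(v_1)>r(v_2)/m_a(v_2)$, then
\begin{align}\label{eqn:two-term}
C(v_1,v_2)=(-1)^{\chi(v_1,v_2)-1}\chi(v_1,v_2).
\end{align}
\end{Theorem}

For $|r(v)|\le1$, write $\DT_\infty(v)$ for the invariant above the last wall. For a class $w$ of rank $0$, we abbreviate $\Omega(w)=\DT_\infty(w)$. Thus $\DT_a^\pm(w)=\Omega(w)$ whenever $c(w)<2a$.

In rank $\pm1$, all semistable objects above the last wall are stable, so $\DT_\infty$ is the Behrend-weighted Euler characteristic of their moduli space. By Theorem \ref{thm:large} and \cite{Beh,PT},
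\begin{align}\label{eqn:DT-PT}
\DT_\infty\left(-\ee^L(1,0,-A,n)\right)=\tau P_{n,A},\qquad\DT_\infty(\ee^L)=\tau.
\end{align}
The hypothesis $H^1(X,\clO_X)=0$ is essential here: it makes the line bundles of a given class a finite reduced set.

Put $P_A(y)=\sum_nP_{n,A}y^n$, and define Laurent series $\Lambda_A(y)$ by
\begin{align}
\log\Big(1+\sum_{A\ne0}P_A(y)q^A\Big)=\sum_{A\ne0}\Lambda_A(y)q^A.
\end{align}
Both vanish unless $A$ is effective.

\begin{Theorem}[Pardon \cite{Par}]\label{thm:MNOP}
Each $\Lambda_A(y)$ is the expansion at $y=0$ of a rational function. Under the substitution $y=-\ee^{it}$, this function becomes $\sum_g\GW_{A,g}t^{2g-2}$.
\end{Theorem}

Applying M\"obius inversion to \eqref{eqn:GV}, with $\operatorname{mob}$ denoting the M\"obius function, we obtain
\begin{align}\label{eqn:Mobius}
\sum_{h\ge0}n_{A,h}\,(y^{-1}+2+y)^{h-1}=\sum_{k\mid A}\frac{\operatorname{mob}(k)}k\,\Lambda_{A/k}\left(-(-y)^k\right).
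\end{align}
The left side is a finite sum by \cite{DIW}, so this is an identity of rational functions.

\section{A necessary condition for semistability}\label{sec:BG}

This section does not use any counting invariants. For $\theta\ge1$, put
\begin{align}
\Psi_\theta(m)=\theta m^2+\theta^2m+\theta^{-2}m^3.
\end{align}

\begin{Theorem}[Asymptotic Bogomolov--Gieseker inequality]\label{thm:BG}
Let $v$ be realized at height $a$. For every $\theta$ with $1\le\theta\le a$, we have
\begin{align}\label{eqn:BG-general}
F_a(v)\le C\,\Psi_\theta(m_\theta(v)).
\end{align}
In particular, if $|r(v)|\le1$ and $a\ge(1+\Delta(v))^{1/6}$, then
\begin{align}\label{eqn:BG}
F_a(v)\le C\,(1+\Delta(v))^{7/6}.
\end{align}
\end{Theorem}

\subsection{Outline of the argument}
Suppose first that $a=\theta$. Semistability of $E$ forces $H^0(E(-j))$ to vanish for $j>b+\theta$, and $H^2(E(-j))$ to vanish for $j<b-\theta$. If these ranges overlapped, then $\chi(E(-j))\le0$ for some $j$, and Riemann--Roch would bound $\ch_3(E)$. They are separated by about $2\theta$ twists. We cross this gap by restricting $E$ to a hyperplane section, where the number of sections can be estimated in terms of the mass. The case $a>\theta$ follows by descending along the ray of $v$.

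\subsection{Preparation}\label{subsec:prep}
We use the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL} in the following form. Let $Y\subset\bP^N$ be a smooth variety of dimension at least $2$, and restrict a slope-semistable torsion-free sheaf on $Y$ to a general linear section of dimension $1$. Then consecutive Harder--Narasimhan slopes of the restriction differ by at most $\deg Y$.

\begin{Lemma}[Torsion-free sheaves]\label{lem:tf}
Let $G$ be a slope-semistable torsion-free sheaf of rank $\rho$ on $X$, and let $j\in\bZ$. For general $S\in|H|$,
\begin{align}
h^0(G(-j)|_S)+h^2(G(-j)|_S)\le C\rho\,\big(|\mu(G)-j|+\rho\big)^2.
\end{align}
\end{Lemma}
\begin{proof}
Put $M=|\mu(G)-j|+\rho\ge1$, and let $\Gamma\subset S$ be a general hyperplane section. The sheaf $G|_S$ is torsion-free, and it is locally free near $\Gamma$. By Grauert--M\"ulich, the Harder--Narasimhan slopes of $G(-j)|_\Gamma$ have absolute value at most $\delta M$.

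Let $G'$ be either $G(-j)|_S$ or $\mathcal Hom(G(-j)|_S,K_S)$, where $K_S=\clO_S(1)$. By Serre duality it suffices to bound $h^0(G')$. A vector bundle $V$ on a smooth curve satisfies $h^0(V)\le\operatorname{rk}(V)\max\{\mu_{\max}(V)+1,0\}$. Since $H^0(G'(-i))=0$ for $i\gg0$, we get
\begin{align*}
h^0(G')\le\sum_{i\ge0}h^0(G'(-i)|_\Gamma)\le\rho\sum_{i\ge0}\max\{\delta(M+1-i)+1,0\}\le C\rho M^2.&\qedhere
\end{align*}
\end{proof}

\begin{Lemma}[Two-dimensional sheaves]\label{lem:torsion}
Let $G$ be a pure $2$-dimensional sheaf on $X$ which is semistable for the slope $e/c$, and let $j\in\bZ$. For general $S\in|H|$,
\begin{align}
h^0(G(-j)|_S)\le\delta\max\{e^j(G),0\}+2\delta^2c(G)^2.
\end{align}
\end{Lemma}
\begin{proof}
Embed $X\subset\bP^N$ by $|H|$. Let $\pi:\bP^N\dashrightarrow\bP^2$ be a general linear projection, so that its center misses the support of $G$. Then $V=\pi_*G$ is torsion-free. Comparing Hilbert polynomials shows that $V$ has rank $\rho=\delta c(G)$ and slope $e(G)/c(G)-\frac32$, and the same formula holds for subsheaves of $G$. The remaining coordinates of $\bP^N$ act by maps $V(-1)\to V$, and the subsheaves of $V$ preserved by these maps are the direct images of subsheaves of $G$.

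Let $V'$ be a non-zero proper step of the Harder--Narasimhan filtration of $V$. If $\mu_{\min}(V')-1>\mu_{\max}(V/V')$, then every map $V'(-1)\to V/V'$ vanishes. In that case $V'$ comes from a subsheaf which destabilizes $G$, and this is impossible. Hence consecutive slopes of $V$ differ by at most $1$, and $\mu_{\max}(V)\le\mu(V)+\rho-1$.

Apply Grauert--M\"ulich to each Harder--Narasimhan factor. It follows that the restriction of $V(-j)$ to a general line is a sum of line bundles of degree at most $\mu(V)-j+2\rho-2$. It therefore has at most $\rho\max\{e^j(G)/c(G)+2\rho,0\}$ independent sections. This restriction is $\pi_*(G(-j)|_S)$, where $S$ is the hyperplane section lying over the line, and $S$ is general.
\end{proof}

\subsection{The estimate at a single height}

\begin{Lemma}\label{lem:base}
If $v$ is realized at height $\theta\ge1$, then $F_\theta(v)\le C\Psi_\theta(m_\theta(v))$.
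\end{Lemma}
\begin{proof}
Put $b=b_\theta(v)$ and $m=m_\theta(v)$, so that $|r(v)|\le m/\theta$. Let $E$ be a $\nu_{\theta,b}$-semistable object of class $v$. Since $E$ has slope $0$, the quantity $e^b-\theta^2r/2$ is non-positive on its subobjects and non-negative on its quotients.

\emph{Step 1: the cohomology sheaves.} Put $\clA=\mathcal H^{-1}(E)$ and $\clB=\mathcal H^0(E)$. Equip $\clA$ with its Harder--Narasimhan filtration. Filter $\clB$ as follows: first take its maximal subsheaf $T$ of dimension at most $1$, then the Harder--Narasimhan filtration for $e/c$ of the torsion of $\clB/T$, and finally the Harder--Narasimhan filtration of the torsion-free quotient. Let $T_k$ be the $2$-dimensional factors. Let $G_i$ be the torsion-free factors of both filtrations, and put $\rho_i=r(G_i)$ and $z_i=|\mu(G_i)-b|$. Then
\begin{align}\label{eqn:mass-sum}
\textstyle\sum_i\rho_iz_i+\sum_kc(T_k)=m.
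\end{align}
If $\clA'\subset\clA$ and $\clB'\subset\clB$ are steps of these filtrations, then $\clA'[1]$ is a subobject and $\clB/\clB'$ is a quotient of $E$ in $\Coh^b$. Therefore
\begin{align}\label{eqn:sub-quot}
e^b(\clA')\ge\tfrac12\theta^2r(\clA'),\qquad e^b(\clB/\clB')\ge\tfrac12\theta^2r(\clB/\clB').
\end{align}
The classical Bogomolov inequality gives $e^b(G_i)\le\frac12\rho_iz_i^2$. Compare this with \eqref{eqn:sub-quot} for the first factor of $\clA$ and the last torsion-free factor of $\clB$. These have the smallest values of $z_i$ in their filtrations, so $z_i\ge\theta$ for all $i$. By \eqref{eqn:mass-sum},
\begin{align}\label{eqn:moments}
\textstyle\sum_i\rho_i\le m/\theta,\qquad\sum_i\rho_iz_i^2\le m^2,\qquad0\le e^b(\clA)\le\frac12m^2.
\end{align}
Let $\clB'$ be the step whose factors are $T$ and those $T_k$ with $e^b(T_k)\ge0$. By \eqref{eqn:sub-quot}, we have $e^b(\clB')\le e^b(\clB)=\frac12\theta^2r(v)+e^b(\clA)$. This gives
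\begin{align}\label{eqn:torsion-sum}
e(T)+\textstyle\sum_k\max\{e^b(T_k),0\}\le\frac12(\theta m+m^2).
\end{align}

\emph{Step 2: restriction to a hyperplane.} Let $j$ be an integer with $|j-b|\le2\theta$. Let $S\in|H|$ be general, so that restriction to $S$ preserves the filtrations above. We claim that the derived restriction of $E$ satisfies
\begin{align}\label{eqn:restriction}
h^0(E(-j)|_S)\le h^1(\clA(-j)|_S)+h^0(\clB(-j)|_S)\le C\,(m^2+\theta m+\theta^{-3}m^3).
\end{align}
We have $|\mu(G_i)-j|\le3z_i$. By Lemma \ref{lem:tf} and \eqref{eqn:moments}, the sum of $h^0$ and $h^2$ over all the sheaves $G_i(-j)|_S$ is at most $C(m^2+\theta^{-3}m^3)$. The sheaf $T|_S$ has length $\delta e(T)$, and $e^j(T_k)\le e^b(T_k)+2\theta c(T_k)$. By Lemma \ref{lem:torsion}, \eqref{eqn:mass-sum} and \eqref{eqn:torsion-sum}, the torsion factors contribute at most $C(m^2+\theta m)$ to $h^0(\clB(-j)|_S)$. Finally, $h^1=h^0+h^2-\chi$ on $S$, and \eqref{eqn:mass-sum} and \eqref{eqn:moments} give
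\begin{align*}
\chi(\clA(-j)|_S)=\delta e^j(\clA)-\tfrac12\delta c^j(\clA)+r(\clA)\chi(\clO_S)\ge-C\theta m.
\end{align*}
This proves \eqref{eqn:restriction}.

\emph{Step 3: Riemann--Roch.} Choose integers $j_\pm$ with $\theta<\pm(j_\pm-b)\le\theta+1$. By Theorem \ref{thm:standard}(ii), $\clO(j_+)$ is semistable of positive slope and $\clO(j_-)[1]$ is semistable of negative slope. Hence
\begin{align*}
H^0(E(-j_+))=0,\qquad H^2(E(-j_-))=\Hom(E,\clO(j_-)[1])^*=0.
\end{align*}
The hypercohomology of $E(-j_-)$ lies in degrees $-1,\ldots,3$. Using the triangles $E(-j-1)\to E(-j)\to E(-j)|_S$ and \eqref{eqn:restriction}, we obtain
\begin{align}\label{eqn:chi-bound}
\chi(E(-j_-))\le h^0(E(-j_-))\le\sum_{j=j_-}^{j_+-1}h^0(E(-j)|_S)\le C\Psi_\theta(m).
\end{align}
On the other hand, $\chi(E(-j_-))=\delta f^{j_-}(v)+\frac1{12}c_2(X)\cdot\ch_1^{j_-}(v)$. Write $\ch_1^b(v)=mH+N$ with $H^2\cdot N=0$. Inequality \eqref{eqn:strong-Bog} reads $\delta(m^2-|N|^2-\theta^2r(v)^2)\ge-Cm^2$, so $|N|\le Cm$. Thus $|c_2(X)\cdot\ch_1^{j_-}(v)|\le Cm$. Also $|f^{j_-}(v)-f^b(v)|\le C\theta^2m$, because $|r(v)|\le m/\theta$, $c^b(v)=m$ and $|e^b(v)|\le\theta m/2$. Now \eqref{eqn:chi-bound} gives $F_\theta(v)\le f^b(v)\le C\Psi_\theta(m)$.
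\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:BG}}\label{subsec:descent}
Fix $\theta$. We prove \eqref{eqn:BG-general}, with the constant of Lemma \ref{lem:base}, by induction on $\Delta(v)\in\delta^{-2}\bZ_{\ge0}$. If $v$ has no wall in $(\theta,a]$, then it is realized at height $\theta$. Since $F_a(v)\le F_\theta(v)$, Lemma \ref{lem:base} applies. This includes the case $\Delta(v)=0$.

Otherwise, $v$ has a splitting $v=\sum_iv_i$ at a height $a'\in(\theta,a]$. The function $\Psi_\theta$ is increasing and superadditive. By Lemma \ref{lem:split}(ii) and the inductive hypothesis,
\begin{align*}
F_a(v)\le F_{a'}(v)=\sum_iF_{a'}(v_i)\le C\sum_i\Psi_\theta(m_\theta(v_i))\le C\Psi_\theta(m_\theta(v)).
\end{align*}
To obtain \eqref{eqn:BG}, take $\theta=(1+\Delta(v))^{1/6}$ and note that $m_\theta(v)^2\le2(1+\Delta(v))$ when $|r(v)|\le1$. \qed

\section{Wall-crossing analysis}\label{sec:walls}

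\subsection{Hypersurfaces of large degree}

\begin{Theorem}[Non-vanishing in rank $0$]\label{thm:divisor}
For every sufficiently large integer $k$,
\begin{align}
\Omega(\ee^{kH}-\ee^{-kH})=(-1)^{\chi(\clO(2k))-1}\,\tau^2\,\chi(\clO(2k))\ne0.
\end{align}
\end{Theorem}
\begin{proof}
The class $v=\ee^{kH}-\ee^{-kH}$ has $(r,c,e,f)=(0,2k,0,k^3/3)$. Hence $\Delta(v)=4k^2$, $b_a(v)=0$ and
\begin{align}
F_a(v)=\tfrac13k(k^2-a^2).
\end{align}
For $a=2k/3$ this equals $5k^3/27$. So $v$ is not realized at height $2k/3$ when $k$ is large, by \eqref{eqn:BG}.

Consider a splitting of $v$ at a height $a\ge2k/3$. Since $\sum_i|r(v_i)|\le2k/a\le3$, one piece $u_+$ has rank $1$, one piece has rank $-1$, and all others have rank $0$. Put $u_-=v-u_+$. By Lemma \ref{lem:split}(i), both $u_\pm$ are realized at height $a$. Their masses $m_\pm\ge a$ add up to $2k$. Thus $a\le k$ and
\begin{align}
\Delta(u_\pm)=(m_\pm-a)(m_\pm+a)\le Y:=4k(k-a)\le2k^2.
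\end{align}
Suppose that $a<k$. Then one of the $\Delta(u_\pm)$ is positive, so $Y\ge\delta^{-2}$. Applying \eqref{eqn:BG} to $u_\pm$ gives
\begin{align}
\tfrac1{12}kY\le F_a(v)=F_a(u_+)+F_a(u_-)\le C(1+Y)^{7/6}\le Ck^{1/3}Y,
\end{align}
which is false for large $k$.

Therefore $a=k$, $m_\pm=k$ and $\Delta(u_\pm)=0$. There is no piece of rank $0$, since such a piece would have positive mass. By Remark \ref{rem:Delta0} and $b_a(u_-)=0$, we have $u_-=-\ee^{-kH}$, and so $u_+=\ee^{kH}$. Conversely, these two classes do form a splitting at height $k$. It is the only splitting at a height $a\ge2k/3$, and the result follows from Theorem \ref{thm:wc} and \eqref{eqn:DT-PT}.
\end{proof}

\subsection{Estimates in rank $-1$}
For $c>0$, define the quadratic polynomial
\begin{align}
\Phi_c(\Delta)=\frac{\Delta^2}{8c}+\frac{c\Delta}4-\frac{c^3}{24}.
\end{align}
It plays the role of Castelnuovo's bound for curves on a surface of degree $\delta c$.

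\begin{Lemma}[Adding a class of rank $0$]\label{lem:identity}
Let $u$ and $w$ be admissible classes of ranks $-1$ and $0$ with $b_a(u)=b_a(w)$. Put $v=u+w$, $m=m_a(u)$, $c=c(w)$, $\Delta_u=\Delta(u)$ and $\Delta=\Delta(v)$. Then
\begin{align}
\Delta&=\Delta_u+2mc+c^2,\label{eqn:Delta-add}\\
\kappa(v)-\kappa(u)-\kappa(w)&=\tfrac12m^2c+mc^2+\tfrac13c^3+\tfrac12c\Delta_u\label{eqn:kappa-add}\\
&=\Phi_c(\Delta)-\frac{\Delta_u(2\Delta-\Delta_u-2c^2)}{8c}.\label{eqn:kappa-add2}
\end{align}
\end{Lemma}
\begin{proof}
We have $m_a(v)=m+c$ and $a^2=m^2-\Delta_u$, which gives \eqref{eqn:Delta-add}. By \eqref{eqn:F}, the identity $F_a(v)=F_a(u)+F_a(w)$ reads
\begin{align*}
\kappa(v)-\tfrac13(m+c)\Delta=\kappa(u)-\tfrac13m\Delta_u+\kappa(w)-\tfrac16c(m^2-\Delta_u).
\end{align*}
Substituting \eqref{eqn:Delta-add} gives \eqref{eqn:kappa-add}. For \eqref{eqn:kappa-add2}, observe that $\Phi_c(\Delta-\Delta_u)=\Phi_c(2mc+c^2)=\frac12m^2c+mc^2+\frac13c^3$.
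\end{proof}

\begin{Lemma}\label{lem:rank0}
If a class $w$ of rank $0$ is realized at a height $a>c(w)/2$, then $\kappa(w)\le C\,c(w)^3$.
\end{Lemma}
\begin{proof}
There are no walls above $c(w)/2$, so $w$ is realized at height $1+c(w)$. Apply \eqref{eqn:BG} and \eqref{eqn:F} at this height, and use $c(w)\ge\delta^{-1}$.
\end{proof}

In rank $-1$, Theorem \ref{thm:BG} bounds $\kappa$ by $m_a\Delta/3$ plus an error. The next lemma improves the factor $\frac13$ to $\frac14$, at the cost of a larger error.

\begin{Lemma}\label{lem:quarter}
If a class $v$ of rank $-1$ is realized at a height $a\ge1+\sqrt{\Delta(v)}$, then
\begin{align}
\kappa(v)\le\tfrac14m_a(v)\Delta(v)+C\Delta(v)^{3/2}.
\end{align}
\end{Lemma}
\begin{proof}
Put $G_a=\kappa-\frac14m_a\Delta$, which is non-increasing in $a$. We show that $G_a(v)\le C_0\Delta^{3/2}$ by induction on $\Delta=\Delta(v)$, for a sufficiently large $C_0=C_0(X,H)$. If $\Delta=0$, then $\kappa(v)=0$ by Remark \ref{rem:Delta0}. So let $\Delta\ge\delta^{-2}$, and put $\theta=1+\sqrt\Delta$.

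If $v$ has no wall in $(\theta,a]$, then it is realized at height $\theta$. Now \eqref{eqn:BG} and \eqref{eqn:F} give $G_a(v)\le\kappa(v)\le C\Delta^{3/2}$.

Otherwise, $v$ has a splitting at a height $a'\in(\theta,a]$. Here $x_{a'}(v)\le\sqrt\Delta<2a'$, so Lemma \ref{lem:split}(iv) applies. Write $v=u+w$, where $w$ is the sum of the pieces of rank $0$. Both $u$ and $w$ are realized at height $a'$, and $c(w)<2a'$. In the notation of Lemma \ref{lem:identity} at height $a'$, formulas \eqref{eqn:Delta-add} and \eqref{eqn:kappa-add} and Lemma \ref{lem:rank0} give
\begin{align*}
G_{a'}(v)-G_{a'}(u)=\kappa(w)+\tfrac14c\,(mc+\Delta_u)+\tfrac1{12}c^3\le Cc\Delta.
\end{align*}
Since $m\ge\sqrt{\Delta_u}$, formula \eqref{eqn:Delta-add} also gives $\sqrt\Delta\ge\sqrt{\Delta_u}+c$. Hence $\Delta^{3/2}-\Delta_u^{3/2}\ge c\Delta$. If $C_0\ge C$, the inductive hypothesis for $u$ yields
\begin{align*}
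G_a(v)\le G_{a'}(v)\le C_0\Delta_u^{3/2}+Cc\Delta\le C_0\Delta^{3/2}.&\qedhere
\end{align*}
\end{proof}

\subsection{Nearly extremal classes}
Fix a positive number $\sigma\in\delta^{-1}\bZ$, and put $\sigma'=\sigma+\frac1{2\delta}$.

\begin{Definition}[Principal and lower splittings]\label{def:principal}
Let $v=u+\sum_iw_i$ be a splitting at a height $a$ with $x_a(v)\le\sigma'<2a$, where $r(u)=-1$ and $r(w_i)=0$. We call it \emph{principal} if it has a single piece $w$ of rank $0$ and $c(w)=\sigma$. We call it \emph{lower} if $c(w_i)<\sigma$ for all $i$.
\end{Definition}

By \eqref{eqn:excess-add} and discreteness, we have $\sum_ic(w_i)\le\sigma$. So every such splitting is either principal or lower. In both cases,
\begin{align}\label{eqn:u-excess}
x_a(u)\le\sigma'-\delta^{-1}<\sigma<2a.
\end{align}

\begin{Theorem}[Wall-crossing for nearly extremal classes]\label{thm:extremal}
Given $\sigma$ and $K>0$, there are constants $\Delta_0$ and $K'$ with the following property. Let $v$ be a class of rank $-1$ with
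\begin{align}\label{eqn:nearly}
\Delta:=\Delta(v)\ge\Delta_0,\qquad\kappa(v)\ge\frac{\Delta^2}{8\sigma}-K\Delta.
\end{align}
\begin{enumerate}[\normalfont(i)]
\item We have
\begin{align}\label{eqn:extremal}
\DT_\infty(v)=\sum_{v=u+w}(-1)^{\chi(w,u)-1}\chi(w,u)\,\Omega(w)\,\DT_\infty(u)+R.
\end{align}
The sum is over the principal splittings of $v$. The remainder $R$ is a finite linear combination of the products $\DT^-_a(u)\prod_i\Omega(w_i)$ associated to the lower splittings.
\item Every principal splitting $v=u+w$ satisfies
\begin{align}\label{eqn:penalty}
\kappa(v)\le\Phi_\sigma(\Delta)-\frac{\Delta(u)}{4\sigma}\Delta+K'.
\end{align}
\end{enumerate}
\end{Theorem}
\begin{proof}
In this proof, implied constants depend on $X,H,\sigma,K$, and $\Delta$ is large.

(i) Put $a_0=\Delta/(2\sigma')-\sigma'/2$. Then $x_{a_0}(v)=\sigma'<2a_0$ and $a_0\ge1+\sqrt\Delta$. If $v$ were realized at height $a_0$, Lemma \ref{lem:quarter} would give $\kappa(v)\le\Delta^2/(8\sigma')+O(\Delta^{3/2})$. This contradicts \eqref{eqn:nearly}, as $\sigma'>\sigma$. Hence $\DT^-_{a_0}(v)=0$, and $\DT_\infty(v)$ is the sum of the right sides of \eqref{eqn:wc} over the walls $a\ge a_0$.

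By Lemma \ref{lem:split}(iv), the splittings at these walls are exactly the principal and lower ones. Their pieces of rank $0$ satisfy $c(w_i)<2a$, so $\DT^-_a(w_i)=\Omega(w_i)$. In a principal splitting we have $x_a(u)\le\frac1{2\delta}$, so $\DT^-_a(u)=\DT_\infty(u)$ by \eqref{eqn:no-wall}. With \eqref{eqn:two-term}, this proves \eqref{eqn:extremal}.

(ii) Use the notation of Lemma \ref{lem:identity}, with $c=\sigma$. By \eqref{eqn:Delta-add}, we have $m\le(\Delta-\Delta_u)/(2\sigma)$. Lemma \ref{lem:quarter} applied to $u$ gives
\begin{align*}
\kappa(u)\le\frac{\Delta_u(\Delta-\Delta_u)}{8\sigma}+C\Delta_u\sqrt\Delta.
\end{align*}
Insert this and Lemma \ref{lem:rank0} into \eqref{eqn:kappa-add2}. We obtain
\begin{align*}
\kappa(v)\le\Phi_\sigma(\Delta)+C\sigma^3-\Delta_u\left(\frac{\Delta-2\sigma^2}{8\sigma}-C\sqrt\Delta\right)\le\frac{\Delta^2}{8\sigma}+O(\Delta)-\frac{\Delta_u\Delta}{16\sigma}.
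\end{align*}
Comparing with \eqref{eqn:nearly} shows that $\Delta_u\le K_1$ for a constant $K_1$.

By \eqref{eqn:excess} and \eqref{eqn:no-wall}, the class $u$ has no walls at or above the height $a_1=1+\sqrt{K_1}+\delta K_1$. Since $a\ge a_0\ge a_1$, the class $u$ is realized at height $a_1$. Lemma \ref{lem:quarter} at this height bounds $\kappa(u)$ above by a constant. Thus $\Delta_u$, $\kappa(u)$ and $\kappa(w)$ are all bounded above, and \eqref{eqn:penalty} follows from \eqref{eqn:kappa-add2}.
\end{proof}

The classes to which we apply this theorem are the following.

\begin{Lemma}[Test classes]\label{lem:test}
Let $w$ be a class of rank $0$ with $c(w)=\sigma$ and $\Omega(w)\ne0$. Put $D=\ch_1(w)$, and let $M$ be an integral divisor class. For $l\in\bZ$, define
\begin{align}
u_l=-\ee^{M-lH},\qquad v_l=u_l+w.
\end{align}
For $l\gg0$, this is a principal splitting of $v_l$. As $l\to\infty$, we have $\Delta(v_l)\to\infty$ and
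\begin{align}
\kappa(v_l)&=\Phi_\sigma(\Delta(v_l))-\frac{|M_\perp|^2}{4\sigma}\Delta(v_l)+O(1),\label{eqn:test-kappa}\\
A(v_l)&=\ch_2(w)+\tfrac12D^2+(lH-M)\cdot D,\label{eqn:test-A}\\
\chi(w,u_l)&=\tfrac12(H^2\cdot D)\,l^2+O(l).\label{eqn:test-chi}
\end{align}
If $M=0$, then $\kappa(v_l)=\Phi_\sigma(\Delta(v_l))+\kappa(w)$.
\end{Lemma}
\begin{proof}
The numbers $\Delta(u_l)=|M_\perp|^2$ and $\kappa(u_l)$ are independent of $l$, and both vanish if $M=0$. We have $b_a(u_l)=\mu(u_l)+m_a(u_l)$ with $\mu(u_l)=-l+O(1)$, while $b_a(w)$ is constant. So the two rays meet at a height $a=l+O(1)$, and $x_a(u_l)\to0$. For large $l$, this height lies above all walls for $u_l$ and $w$. Hence both classes are realized there, by Theorem \ref{thm:large}(iii) and because $\Omega(w)\ne0$. Moreover, $x_a(v_l)=\sigma+x_a(u_l)\le\sigma'$. The statements about $\Delta$ and $\kappa$ follow from Lemma \ref{lem:identity}. Formula \eqref{eqn:test-A} follows from \eqref{eqn:rank-1}, and \eqref{eqn:test-chi} from $\chi(w,u_l)=\int_X\ee^{lH-M}w\operatorname{td}(X)$.
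\end{proof}

\section{Non-vanishing of the Gopakumar--Vafa invariants}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof-main}
By Theorem \ref{thm:divisor}, there are classes of rank $0$ with $\Omega\ne0$. Let $\sigma$ be the least value of $c$ on these classes. On those with $c=\sigma$, the function $\kappa=f-e^2/(2\sigma)$ has bounded denominators, and it is bounded above by Lemma \ref{lem:rank0}. Choose $w$ with $\Omega(w)\ne0$ and $c(w)=\sigma$ for which $\kappa(w)$ is largest. Put
\begin{align}
D=\ch_1(w),\qquad s=H^2\cdot D=\delta\sigma,\qquad\Omega=\Omega(w).
\end{align}
The class $D$ is effective by Theorem \ref{thm:large}(i). Let $v_l=u_l+w$ be the test class with $M=0$, and write
\begin{align}
v_l=-\ee^{-lH-D}\big(1,0,-A_l,1-h(l)\big),\qquad\chi(l)=\chi(w,u_l).
\end{align}
By \eqref{eqn:test-A}, we have $A_l=A_0+lH\cdot D$.

\begin{Lemma}[Extremal stable pairs]\label{lem:PT}
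There are a linear function $\lambda$ on $H_2(X,\bQ)$ and a constant $B_0$ such that
\begin{align}\label{eqn:B}
B(A)=\frac{(H\cdot A)^2}{2s}+\lambda(A)+B_0
\end{align}
has the following properties. If $H\cdot A$ is large, then $P_{n,A}=0$ for $n<-B(A)$. If $l$ is large, then $h(l)-1=B(A_l)$ and
\begin{align}
P_{1-h(l),A_l}=(-1)^{\chi(l)-1}\chi(l)\,\Omega.
\end{align}
\end{Lemma}
\begin{proof}
Let $v$ be a class of rank $-1$ such that $\Delta=\Delta(v)$ is large and
\begin{align}\label{eqn:above}
\kappa(v)\ge\Phi_\sigma(\Delta)+\kappa(w).
\end{align}
Theorem \ref{thm:extremal} applies with $K=1$. By the minimality of $\sigma$, the remainder $R$ vanishes. Suppose that a principal splitting $v=u'+w'$ contributes a non-zero term to \eqref{eqn:extremal}. By \eqref{eqn:penalty}, \eqref{eqn:above} and the discreteness of the discriminant, $\Delta(u')=0$. So $u'=-\ee^{\ell H}$ by Remark \ref{rem:Delta0}, and $\ell=\sigma-c(v)$ is determined by $v$. Thus at most one term is non-zero. Moreover, \eqref{eqn:kappa-add2} gives $\kappa(v)=\Phi_\sigma(\Delta)+\kappa(w')$. By the maximality of $\kappa(w)$, equality must hold in \eqref{eqn:above}.

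It follows that $\DT_\infty(v)=0$ if the inequality \eqref{eqn:above} is strict. For $v=v_l$, equality holds by Lemma \ref{lem:test}, and the only term comes from $v_l=u_l+w$. Since $\DT_\infty(u_l)=\tau$, we get
\begin{align*}
\DT_\infty(v_l)=(-1)^{\chi(l)-1}\chi(l)\,\Omega\,\tau.
\end{align*}
Now take $v=-\ee^{-lH-D}(1,0,-A,n)$. By \eqref{eqn:Delta-kappa}, the inequality \eqref{eqn:above} is equivalent to $-n\ge B(A)$, where
\begin{align*}
B(A)=\delta\,\Phi_\sigma\left(|D_\perp|^2+\frac{2H\cdot A}\delta\right)+\delta\kappa(w)+D_\perp\cdot A-\frac{D_\perp^3}6.
\end{align*}
This function has the form \eqref{eqn:B}, and the lemma follows from \eqref{eqn:DT-PT}.
\end{proof}

For a Laurent series $\varphi(y)$, let $\pol\varphi=-\operatorname{ord}_{y=0}\varphi$ be the order of its pole.

\begin{Lemma}[From stable pairs to BPS numbers]\label{lem:log}
Suppose that $H\cdot A$ is large. Then $\Lambda_A$ and $\sum_hn_{A,h}(y^{-1}+2+y)^{h-1}$ both differ from $P_A$ by series with $\pol<B(A)$.
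\end{Lemma}
\begin{proof}
There are finitely many effective classes of bounded degree. By Lemma \ref{lem:PT}, there is therefore a constant $C_1\ge|B_0|$ such that
\begin{align}\label{eqn:pole}
\pol P_{A'}\le\frac{(H\cdot A')^2}{2s}+\lambda(A')+C_1
\end{align}
for all $A'\ne0$. Put $d=H\cdot A$. The difference $\Lambda_A-P_A$ is a linear combination of products of $p\ge2$ series $P_{A'}$, whose classes are effective and add up to $A$. Their degrees $d_i\ge1$ satisfy
\begin{align*}
\textstyle d^2-\sum_id_i^2=\sum_id_i(d-d_i)\ge(p-1)d.
\end{align*}
So such a product has $\pol\le B(A)+(p+1)C_1-(p-1)d/(2s)$, and this is less than $B(A)$ once $d>6sC_1$. This proves the claim about $\Lambda_A$.

It follows that \eqref{eqn:pole} holds for all the series $\Lambda_{A'}$ as well, after increasing $C_1$. A term with $2\le k\le d$ on the right side of \eqref{eqn:Mobius} therefore has
\begin{align*}
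\pol\le\frac{d^2}{2sk}+\lambda(A)+kC_1\le\frac{d^2}{4s}+\lambda(A)+C_1d,
\end{align*}
which is less than $B(A)$ for large $d$.
\end{proof}

The expansion of $(y^{-1}+2+y)^{h-1}$ begins with $y^{1-h}$. So Lemmas \ref{lem:PT} and \ref{lem:log} show that $n_{A,h}=0$ whenever $H\cdot A$ is large and $h-1>B(A)$. They also show that $n_{A_l,h(l)}=P_{1-h(l),A_l}$ for large $l$. This is \eqref{eqn:main}. The leading terms of $h(l)$ and $\chi(l)$ are given by \eqref{eqn:B} and \eqref{eqn:test-chi}. Part (ii) follows because $|\lambda(A)|\le C\,H\cdot A$ for effective $A$, and because only finitely many non-zero $n_{A,h}$ have bounded degree. \qed

\subsection{Proof of Theorem \ref{thm:span}}
Suppose that there is a non-zero $\xi\in H^2(X,\bQ)$ such that $\xi\cdot A=0$ whenever $n_{A,h}\ne0$. By \eqref{eqn:GV} and Theorem \ref{thm:MNOP}, we have $P_{n,A}=0$ whenever $\xi\cdot A\ne0$. Thus every admissible class $u$ of rank $-1$ satisfies
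\begin{align}\label{eqn:assumption}
\xi\cdot A(u)\ne0\quad\Longrightarrow\quad\DT_\infty(u)=0.
\end{align}
We will find a test class which contradicts this.

\begin{Definition}
A class $w$ of rank $0$ is \emph{$\xi$-null} if $\xi\cdot\ch_1(w)=0$ in $H^4(X,\bQ)$ and $\xi\cdot\ch_2(w)=0$. It is \emph{essential} if it is not $\xi$-null and $\Omega(w)\ne0$.
\end{Definition}

By \eqref{eqn:rank-1}, adding a $\xi$-null class to a class $u$ of rank $-1$ does not change $\xi\cdot A(u)$. The hard Lefschetz theorem gives $\xi\cdot H\ne0$, so the classes of Theorem \ref{thm:divisor} are essential. In this subsection, let $\sigma$ be the least value of $c$ on essential classes. Lower splittings may now have pieces with $\Omega\ne0$. The next lemma shows that they still do not contribute.

\begin{Lemma}\label{lem:null}
Let $u$ be admissible of rank $-1$, with $\xi\cdot A(u)\ne0$ and $x_a(u)<\sigma<2a$. Then $\DT^-_a(u)=0$.
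\end{Lemma}
\begin{proof}
We use induction on $\Delta(u)$. By \eqref{eqn:assumption}, it is enough to show that every term of \eqref{eqn:wc} at a wall $a'\ge a$ vanishes. By Lemma \ref{lem:split}(iv), such a term is a multiple of $\DT^-_{a'}(u')\prod_i\Omega(w_i)$, where $u=u'+\sum_iw_i$, $c(w_i)<\sigma$ and $x_{a'}(u')<\sigma$. If all the $\Omega(w_i)$ are non-zero, then all the $w_i$ are $\xi$-null, by the choice of $\sigma$. Then $\xi\cdot A(u')\ne0$. Since $\Delta(u')<\Delta(u)$, we get $\DT^-_{a'}(u')=0$.
\end{proof}

Let $\clD$ be the set of first Chern characters of essential classes with $c=\sigma$. It consists of effective classes of a fixed degree, so it is finite. Differences of its elements are orthogonal to $H^2$. Choose a vertex $D$ of the convex hull of $\clD$, and an essential class $w$ with $\ch_1(w)=D$. The cone
\begin{align}\label{eqn:cone}
\{M\in H^2(X,\bR):\langle M_\perp,D'-D\rangle\ge0\text{ for all }D'\in\clD\}
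\end{align}
has non-empty interior. Since $w$ is not $\xi$-null, the affine function
\begin{align*}
M\mapsto\xi\cdot\left(\ch_2(w)+\tfrac12D^2-M\cdot D\right)
\end{align*}
is not identically zero. Choose an integral class $M$ in \eqref{eqn:cone} at which it does not vanish, and let $v_l=u_l+w$ be the associated test class. By \eqref{eqn:test-A}, we have $\xi\cdot A(v_l)\ne0$ for all large $l$. By \eqref{eqn:test-kappa}, Theorem \ref{thm:extremal} applies to $v_l$ for large $l$, with $K$ independent of $l$. We make two claims about \eqref{eqn:extremal}.

\begin{enumerate}
\item \emph{The remainder $R$ vanishes.}

In a lower splitting $v_l=u+\sum_iw_i$ with all $\Omega(w_i)\ne0$, every $w_i$ is $\xi$-null. So $\xi\cdot A(u)\ne0$. By \eqref{eqn:u-excess} and Lemma \ref{lem:null}, we have $\DT^-_a(u)=0$.

\item \emph{For large $l$, the only principal splitting with a non-zero term is $u_l+w$.}

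Let $v_l=u'+w'$ be a principal splitting with $\Omega(w')\DT_\infty(u')\ne0$. Then $\xi\cdot A(u')=0$ by \eqref{eqn:assumption}, so $w'$ is not $\xi$-null. Hence $D'=\ch_1(w')$ lies in $\clD$. Comparing \eqref{eqn:penalty} with \eqref{eqn:test-kappa}, and using discreteness, gives $\Delta(u')\le|M_\perp|^2$ for large $l$. On the other hand, $L(u')=M-lH+D'-D$. By \eqref{eqn:Delta-kappa} and \eqref{eqn:cone},
\begin{align*}
\Delta(u')\ge|M_\perp|^2+|D'-D|^2+\frac{2H\cdot A(u')}\delta.
\end{align*}
The class $A(u')$ is effective or zero, because $\DT_\infty(u')\ne0$. Therefore $D'=D$ and $A(u')=0$. Since $P_{n,0}=0$ for $n\ne0$, we conclude that $u'=u_l$ and $w'=w$.
\end{enumerate}

The two claims give $\DT_\infty(v_l)=\pm\tau\,\chi(w,u_l)\,\Omega(w)$. This is non-zero for large $l$ by \eqref{eqn:test-chi}, which contradicts \eqref{eqn:assumption}. \qed

\section{Application to pseudo-holomorphic curves}\label{sec:application}

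The algebraic and symplectic Gromov--Witten invariants of $X$ agree \cite{LT}, and the latter are invariant under deformation of the symplectic form. So Theorems \ref{thm:main} and \ref{thm:span} apply to $(X,\omega)$ for every $\omega$ as in Corollary \ref{cor:curves}.

We recall the cluster counts of Ionel--Parker \cite[Structure Theorem and Section 3]{IP}. They are the unique integers $e_{A,g}$ for which the series \eqref{eqn:GV} equals
\begin{align}\label{eqn:cluster}
\sum_{A\ne0,\ g\ge0}e_{A,g}\,\GW^{\mathrm{elem}}_g(q^A,t).
\end{align}
Here the series of an elementary cluster is
\begin{align}\label{eqn:elem}
\GW^{\mathrm{elem}}_g(q,t)=\log\Bigg(1+\sum_{k\ge1}q^k\sum_{\pi\vdash k}\ \prod_{\square\in\pi}\left(2\sin\frac{\operatorname{hk}(\square)\,t}2\right)^{2g-2}\Bigg),
\end{align}
where $\operatorname{hk}(\square)$ is the hook length of a box of the partition $\pi$. Let $E_{g,k}(y)$ be the coefficient of $q^k$ in \eqref{eqn:elem}, viewed as a rational function of $y=-\ee^{it}$.

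\begin{Lemma}\label{lem:elem}
If $g\le1$, then $E_{g,k}$ is regular at $y=0$. If $g\ge2$ and $k\ge2$, then $\pol E_{g,k}=(g-1)k(k+1)/2$, and the leading Laurent coefficient is $\pm2$.
\end{Lemma}
\begin{proof}
The expansion of $(2\sin\frac{jt}2)^{2g-2}$ begins with $\pm y^{-j(g-1)}$. This proves the first claim. The sum of the hook lengths of $\pi$ is $k$ plus the number of pairs of boxes which share a row or a column. It is at most $k(k+1)/2$. Equality holds exactly for the single row and the single column, and these have the same hook lengths. Since $k(k+1)/2$ is strictly superadditive, the products introduced by the logarithm have poles of smaller order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
(i) If $n_{A,h}\ne0$, then \eqref{eqn:Mobius} shows that $\GW_{A/k,g}\ne0$ for some $k$ and $g$. So the class $A/k$ is represented by a stable $J$-holomorphic map, and it is a non-negative integer combination of classes of $J$-curves. Now apply Theorem \ref{thm:span}.

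(ii) If all classes with $e_{A,g}\ne0$ lay in a hyperplane, then by \eqref{eqn:cluster} so would all classes with $n_{A,h}\ne0$. This contradicts Theorem \ref{thm:span}.

Suppose that only finitely many $e_{A,g}$ are non-zero. Let $A_l$ be as in \S\ref{subsec:proof-main}, and put $d=H\cdot A_l$. By Lemmas \ref{lem:PT} and \ref{lem:log}, for large $l$ the function $\Lambda_{A_l}$ has a pole at $y=0$ with leading coefficient $\pm\chi(l)\Omega$. This coefficient is unbounded in $l$. On the other hand,
\begin{align}
\Lambda_{A_l}=\sum_{g\ge0}\ \sum_{kA=A_l}e_{A,g}\,E_{g,k}.
\end{align}
For large $l$, every non-zero term has $k\ge2$. By Lemma \ref{lem:elem}, a non-zero term with $g\ge2$ has a pole of order
\begin{align}
\frac{g-1}2\left(\frac{d^2}{(H\cdot A)^2}+\frac d{H\cdot A}\right).
\end{align}
As a polynomial in $d$, this determines $g$ and $H\cdot A$, and hence the term. Only finitely many such polynomials occur. So for large $l$, different terms have poles of different orders. The leading coefficient of $\Lambda_{A_l}$ is then one of the finitely many numbers $\pm2e_{A,g}$, which is a contradiction.
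\end{proof}

\end{document}
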